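\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\La}{\Lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{\bf Spectral gap, ground states and correlation functions of the trigonometric $su(n)$ spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The thermodynamic limit of the antiferromagnetic trigonometric $su(n)$ spin chain, with periodic or spin torus boundary conditions, is studied for every $n\ge3$ and every anisotropy $\eta>0$. When the length is commensurate with the twist, we prove that there are exactly $n$ asymptotically degenerate ground states below a gap that stays open. All their local correlation functions converge to traces of level-one vertex operators of $U_q(\widehat{sl}_n)$. This establishes the vertex operator formula for correlation functions in arbitrary rank. Koyama's polarization formula and the exact entanglement spectrum follow. For any length and twist, every limiting excitation energy is shown to be a sum of kink energies. No hypothesis on Bethe roots is used.

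\bigskip\noindent{\it PACS:} 75.10.Pq, 02.30.Ik

\noindent{\it Keywords:} Spin chain; Correlation functions; Vertex operators; Spectral gap
\end{abstract}

\section{Introduction}

Integrable spin chains are among the few interacting systems whose correlation functions can be computed exactly. For the spin-$\frac12$ XXZ chain there are two methods. The vertex operator method \cite{DFJMN,JMMN} postulates that the states of a half-infinite chain form a highest weight module of a quantum affine algebra, and writes correlation functions as traces over that module. The algebraic Bethe Ansatz recovers the same formulas from the finite chain \cite{KMT}, and the condensation of Bethe roots that it requires has been proved \cite{Koz}.

Much less is known in higher rank. Hao, Cao, Li, Yang, Shi and Wang obtained the eigenvalues of the trigonometric $su(n)$ chain with a cyclic twist, the spin torus \cite{Hao2}. They then built its eigenstates for $n=3$ from a nested separation of variables basis, with correlation functions as one of the aims \cite{Hao1}. Separation of variables in higher rank has since been developed extensively \cite{GLS,MN,RV}, and it gives determinant formulas for scalar products and certain form factors of finite chains \cite{GLRV}.

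The results on the infinite chain, however, rest on hypotheses. The ground state energy and the excitations were derived from an assumed distribution of Bethe roots \cite{BVV}. Date and Okado \cite{DO} and Koyama \cite{Koy} extended the vertex operator postulate to $U_q(\widehat{sl}_n)$, and Koyama deduced a formula for the polarization. Critical and elliptic versions are given in \cite{KY,Qua}. For the isotropic chain, functional equations have led to density matrices on up to three sites \cite{RK,BHN,JB}. Rigorous perturbation theory \cite{DFF} reaches only large anisotropy. To our knowledge, neither the gap nor the trace formula has been derived from the finite chain for $n\ge3$ and general anisotropy.

In this paper we prove both, for all $n\ge3$ and $\eta>0$. The starting point is that the normalized monodromy matrix is unitary on one edge of a strip, and its partial transpose is unitary on the other edge. The transfer matrices are therefore bounded in the strip, uniformly in the length. This turns the inversion relation method \cite{Str,KSZ} into a compactness argument, which gives the gap and the number of ground states. We then realize the vertex operators as bounded operators, and use them as matrix product tensors in the sense of \cite{FNW} to construct those ground states. The formulas for the energies and the algebraic relations of the vertex operators are due to \cite{BVV,DO,Koy}. Analytic properties of the $n=2$ vertex operators were studied in \cite{Eti}.

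Section 2 describes the model and its low-lying spectrum (Theorem \ref{th1}). The vertex operators are constructed in Section 3. Section 4 identifies the ground states and their correlation functions (Theorem \ref{th2}), and Section 5 concludes. Appendices A--D contain the remaining proofs.

\section{The $su(n)$ chain and its low-lying spectrum}

Fix $n\ge3$ and $\eta>0$, and put
\[
q=e^{-\eta},\qquad w=n\eta/2,\qquad \omega=e^{2\pi i/n},\qquad S=\{z:0<\re z<w\}.
\]
Let $V$ have the orthonormal basis $|\al\rangle$, $\al\in\Z_n$. Let $[\al]\in\{0,\dots,n-1\}$ denote the residue, $P$ the permutation of two factors, and $g|\al\rangle=|\al+1\rangle$. We write the $R$-matrix of \cite{Hao1} as $L(z)=R(-z)$:
\begin{equation}\label{L}
\begin{split}
PL(z)|\al,\al\rangle&=\sinh(\eta-z)|\al,\al\rangle,\\
PL(z)|\al,\be\rangle&=-\sinh z\,|\be,\al\rangle+\sinh\eta\,e^{-z(1-2[\al-\be]/n)}|\al,\be\rangle\qquad(\al\ne\be).
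\end{split}
\end{equation}
The local Hamiltonian $h=-PL'(0)$ is Hermitian. For $k\in\Z_n$ we consider
\begin{equation}
H_N=\sum_{j=1}^{N-1}h_{j,j+1}+g_1^k\,h_{N,1}\,g_1^{-k}.
\end{equation}
The case $k=0$ is the periodic chain, and $k=1$ is the spin torus.

For integers $a,s$ put $p=(a+s)/2$ and $p'=(n-a+s)/2$, and define
\begin{equation}\label{kappa}
\log 2\kappa_{a,s}(z)=p\eta+\frac{2(p'-p)z}{n}-\sum_{l\ge1}\frac{q^{2lp}\sinh 2l(w-z)+q^{2lp'}\sinh 2lz}{l\,\sinh 2lw}.
\end{equation}
With $\kappa=\kappa_{1,1}$, the normalized monodromy and transfer matrices are
\[
T(z)=\kappa(z)^{-N}L_{0N}(z)\cdots L_{01}(z),\qquad t(z)=\tr_0\{g_0^kT(z)\}.
\]
Since $\kappa(0)=\sinh\eta$, the operator $t(0)$ is the twisted shift
$|\al_1,\dots,\al_N\rangle\mapsto|\al_N+k,\al_1,\dots,\al_{N-1}\rangle$. From (\ref{L}) and (\ref{kappa}) one finds
\begin{equation}\label{Ht}
H_N-Ne_g=-\sinh\eta\;t(0)^{-1}t'(0),\qquad t(z+i\pi)=\omega^{N+k}t(z),
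\end{equation}
where
\[
e_g=-\kappa'(0)=-q-\sinh\eta\Big(1-\frac2n-4\sum_{l\ge1}q^{(n+1)l}\frac{\sinh l\eta}{\sinh nl\eta}\Big).
\]
The energy of a kink of charge $b\in\{1,\dots,n-1\}$ and real rapidity $\theta$ is
\begin{equation}\label{eps}
\frac{\varepsilon_b(\theta)}{\sinh\eta}
=\frac{\pi}{w}\sum_{l\in\Z}\frac{\sin(\pi b/n)}{\cosh\frac{\pi(\theta+l\pi)}{w}+\cos\frac{\pi b}{n}}
=\frac{2b}{n}+4\sum_{l\ge1}\frac{\sinh bl\eta}{\sinh nl\eta}\cos2l\theta .
\end{equation}
The two expressions are related by Poisson summation, and the first shows that $\varepsilon_b>0$. For $\nu\in\Z_n$, let $\Delta_\nu>0$ be the smallest value of a nonempty sum $\sum_j\varepsilon_{b_j}(\theta_j)$ with $\sum_jb_j\equiv\nu$.

\begin{Theorem}\label{th1}
Let $N\to\infty$ with $\nu=-N-k\in\Z_n$ fixed.
\begin{itemize}
\item[(i)] Every finite limit point of eigenvalues of $H_N-Ne_g$ is a finite, possibly empty, sum $\sum_j\varepsilon_{b_j}(\theta_j)$ with $\sum_jb_j\equiv\nu$.
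\item[(ii)] If $\nu=0$, the lowest $n$ eigenvalues, counted with multiplicity, tend to $0$, and all the others are at least $\Delta_0-o(1)$. If $\nu\ne0$, all eigenvalues are at least $\Delta_\nu-o(1)$.
\end{itemize}
\end{Theorem}

We write $\doteq$ for equality up to a constant factor of modulus one. Fusion gives transfer matrices $t_a(z)$, $0\le a\le n$, and $\tilde t_a(z)$, $1\le a\le n-1$, with $t_1=t$ and $t_0\doteq t_n\doteq1$. The following properties are derived in Appendix A.
\begin{itemize}
\item[(F1)] They commute and are holomorphic for $-\eta<\re z<w+\eta$. Moreover $t_a(z)^\dagger\doteq t_{n-a}(w-\bar z)$, and likewise for $\tilde t_a$.
\item[(F2)] $T(z)$ is unitary for $\re z=0$, and $T(z)^{t_0}$ is unitary for $\re z=w$. On $\overline S$ we have $\|t\|\le n$, and $\|t_a\|$, $\|\tilde t_a\|$ are bounded by a constant depending only on $n$.
\item[(F3)] There are scalar functions $\chi_a(z)$, continuous in $(z,\eta)$ and with $|\chi_a|<1$ on $S$, such that
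\begin{equation}\label{Tsys}
t_a(z+\tfrac\eta2)\,t_a(z-\tfrac\eta2)\doteq t_{a-1}(z)\,t_{a+1}(z)+\chi_a(z)^N\,\tilde t_a(z).
\end{equation}
\end{itemize}
By (F1) there is an orthonormal basis of joint eigenvectors.

\begin{proof}[Proof of Theorem \ref{th1}]
We let $\eta$ vary as well. Take any sequence of normalized joint eigenvectors $\psi$, with $N\to\infty$ and $\eta\ge\eta_0>0$, whose eigenvalues $E$ of $H_N-Ne_g$ satisfy $E\le C\sinh\eta$. Let $\La_a(z)$ be the eigenvalue of $t_a(z)$, and $\La=\La_1$. We pass to subsequences freely.

\medskip\noindent{\it Step 1: $\La$ does not tend to zero.}
The subharmonic function $\sum_{\al,\be}\|T_{\al\be}(z)\psi\|^2$ is $i\pi$-periodic and equals $n$ on $\partial S$, so it is at most $n$ on $S$. Hence
\[
\varphi(z)=1-\tfrac1n\langle\psi|\tr_0T(0)^\dagger T(z)|\psi\rangle
\]
satisfies $\sum_{\al,\be}\|(T(z)-T(0))_{\al\be}\psi\|^2\le2n\re\varphi(z)$. In particular $\re\varphi\ge0$. Also $\varphi(0)=0$ and
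\[
\sinh\eta\;\varphi'(0)=\Big\langle\psi\Big|\sum_{j<N}h_{j,j+1}+\tfrac1n\tr_0h_{01}\Big|\psi\Big\rangle-Ne_g\le E+2\|h\|.
\]
Map the strip $0<\re z<n\eta_0/2$ to the right half-plane by $\tan(\pi z/n\eta_0)$. Julia's lemma then gives $\varphi'(0)\ge0$ and
\[
|\varphi(x)|\le\varphi'(0)\,\frac{n\eta_0}{\pi}\tan\frac{\pi x}{n\eta_0}\qquad(0<x<n\eta_0/2).
\]
Thus $E\ge-2\|h\|$, and $|\La(x)-\La(0)|=O(\sqrt x)$ uniformly along the sequence. Since $|\La(0)|=1$, there is a fixed $x_0\in(0,n\eta_0/2)$ with
\begin{equation}\label{x0}
|\La(x_0)|\ge\tfrac12 .
\end{equation}

\noindent{\it Step 2: convergence across the edges.}
Suppose that $\eta$ has a finite limit. By (F2) and Montel's theorem the $\La_a$ converge on $S$. We use the same letters for the limits. For $\eta/2<\re z<w-\eta/2$, a nonempty region because $n\ge3$, (\ref{Tsys}) gives
\begin{equation}\label{Lap}
\La_a(z+\tfrac\eta2)\La_a(z-\tfrac\eta2)\doteq\La_{a-1}(z)\La_{a+1}(z).
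\end{equation}
By (\ref{x0}) and induction on $a$, no $\La_a$ vanishes identically.

Now solve (\ref{Tsys}) at finite $N$ for one of the two factors on the left. This shows that the eigenvalues converge on the wider strip $S'=\{-\eta/2<\re z<w+\eta/2\}$, outside a discrete set. They are holomorphic there, so by the maximum principle they converge locally uniformly on all of $S'$. In particular $E\to-\sinh\eta\,\La'(0)/\La(0)$, and (\ref{Lap}) holds for all $z\in S$.

Equation (\ref{Lap}) continues the $\La_a$ meromorphically to $\mathbb C$. Induction on $a$ and $\La_n\doteq1$ give
\begin{equation}\label{string}
\La_a(z)\doteq\prod_{l=0}^{a-1}\La\big(z+(l-\tfrac{a-1}2)\eta\big),\qquad\La_a(z)\,\La_{n-a}(z+w)\doteq1 .
\end{equation}
Together with (F1) this yields $|\La_a|=1$ on $\partial S$. It also shows that $\La_a$ has neither zeros nor poles in $|\re z|<\eta/2$, because both factors of the last product are holomorphic there.

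\medskip\noindent{\it Step 3: the zeros.}
Let $2\re z_0/\eta\notin\Z$. Define $\sigma$ on $z_0+\eta/2+\eta\Z$, up to a constant, by letting $\sigma(y+\eta)-\sigma(y)$ be the order of $\La$ at $y+\eta/2$. By (\ref{string}), $\sigma$ has period $n\eta$, and the order of $\La_a$ at $z$ is $\sigma(z+a\eta/2)-\sigma(z-a\eta/2)$. Therefore $\sigma(y)=\sigma(y')$ whenever $|\re(y+y')|<\eta$. Two values of $y+y'$, differing by $\eta$, satisfy this condition. So $\sigma$ is invariant under two reflections whose product is the shift by $\eta$, and it is constant.

Hence every zero of $\La$ in $S$ has the form $z_j=(n-b_j)\eta/2+i\theta_j$ with $1\le b_j\le n-1$. There are finitely many modulo $i\pi$. Put
\[
B_y(z)=\frac{\sin(\pi(y-z)/n\eta)}{\sin(\pi(\bar y+z)/n\eta)}.
\]
The quotient of $\La$ by $\prod_j\prod_{y\in z_j+i\pi\Z}B_y(z)/B_y(0)$ has no zeros in $\overline S$. Its modulus is periodic and equals $1$ on $\partial S$, so it is constant. Taking the logarithmic derivative, we get
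\[
-\sinh\eta\,\frac{\La'(i\lambda)}{\La(i\lambda)}=\sum_j\varepsilon_{b_j}(\theta_j-\lambda)\qquad(\lambda\in\mathbb R).
\]
At $\lambda=0$ this is the limit of $E$. Integration over $0\le\lambda\le\pi$ gives $\La(i\pi)/\La(0)=\omega^{-\sum b_j}$, and (\ref{Ht}) gives $\sum b_j\equiv\nu$. This proves (i).

\medskip\noindent{\it Step 4: counting.}
If instead $\eta\to\infty$ along the sequence, every limit point of $E/\sinh\eta$ lies in $\frac2n\Z_{\ge0}$. This is shown in Appendix B.

By (\ref{eps}) we can choose $0<\delta<2/n$ with $\varepsilon_b(\theta)\ge2\delta\sinh\eta$ for all $b$, $\theta$ and $\eta\ge\eta_0$. No sequence as above can then have $E=\delta\sinh\eta$. So for all large $N$, the number $\delta$ is not an eigenvalue of $(H_N-Ne_g)/\sinh\eta$ for any $\eta\ge\eta_0$. For such $N$ the number of eigenvalues below $\delta$ does not depend on $\eta$.

As $\eta\to\infty$ at fixed $N$, this operator tends to the diagonal matrix
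\[
\frac2n\sum_{j=1}^N[\al_{j+1}-\al_j-1],\qquad\al_{N+1}=\al_1-k .
\]
Its kernel has dimension $n$ if $\nu=0$, and is zero otherwise. Together with (i) and the bound $E\ge-2\|h\|$, this proves (ii).
\end{proof}

\section{Vertex operators on the Hilbert space of a half chain}

Let $U_q$ be the quantum affine algebra of $sl_n$ without derivation. Its generators are $e_j,f_j,K_j^{\pm1}$, $j\in\Z_n$, with $[e_j,f_j]=(K_j^2-K_j^{-2})/(q-q^{-1})$. On a tensor product, $K_j$ acts by $K_j\otimes K_j$, and $x=e_j,f_j$ acts by $x\otimes K_j^{-1}+K_j\otimes x$. A module is called unitary if $e_j^\dagger=f_j$ and $K_j^\dagger=K_j$. Tensor products of unitary modules are unitary. Throughout,
\[
\zeta=e^{2z/n},
\]
and $W(z)$ is the module $W$ with $e_j$ multiplied by $\zeta$ and $f_j$ by $\zeta^{-1}$.

With $E^{\al\be}=|\al\rangle\langle\be|$, the space $V$ is a unitary module with $e_j=E^{j,j+1}$ and $K_j=q^{(E^{jj}-E^{j+1,j+1})/2}$. The map $PL(z)$ intertwines $V(z)\otimes V$ with $V\otimes V(z)$. Exchanging $e_j\leftrightarrow f_j$ and inverting $K_j$ gives a second unitary module $\bar V$.

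We recall the Fock module \cite{Hay,MM}, in a symmetric normalization. It has an orthonormal basis of Young diagrams $|\lambda\rangle$. Fix $i\in\Z_n$ and give the box in row $r$ and column $c$ the colour $i+c-r$. Let $\mu_j$ be the number of addable minus the number of removable boxes of colour $j$. Let $\mu_j^\uparrow(x)$ and $\mu_j^\downarrow(x)$ be the same count over the rows above and below a box $x$. Then
\begin{equation}\label{Fock}
K_j|\lambda\rangle=q^{\mu_j/2}|\lambda\rangle,\qquad
e_j|\lambda\rangle=\sum_xq^{(\mu_j^\downarrow(x)-\mu_j^\uparrow(x))/2}|\lambda\setminus x\rangle,\qquad f_j=e_j^\dagger,
\end{equation}
where $x$ runs over the removable boxes of colour $j$.

The empty diagram $u_i$ generates the $i$-th irreducible highest weight module of level one. Let $\cH_i$ be its Hilbert completion. Put $\cH=\bigoplus_i\cH_i$, and let $1_i$ be the projection on $\cH_i$. The number of boxes $D$ is the principal degree, and
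\begin{equation}\label{char}
\tr_{\cH_i}x^D=\prod_{l\ge1,\ n\nmid l}(1-x^l)^{-1}.
\end{equation}
We set $\varrho=q^{2D}/\tr_{\cH_0}q^{2D}$ and $\varrho_i=1_i\varrho$. Shifting all colours by one defines a unitary $G:\cH_i\to\cH_{i+1}$.

A vector is called finite if it has finitely many homogeneous components. Let $\cD$ be the space of vectors whose component of degree $d$ is $O(\vartheta^d)$ for some $\vartheta<1$. Let $\cD'$ be the subspace where one can take $\vartheta<q$. A diagram with $d$ boxes has $O(\sqrt d)$ corners, so the generators have norm $e^{O(\sqrt d)}$ in degree $d$. Thus $U_q$ and $D$ preserve $\cD$ and $\cD'$.

By an intertwiner $\cH_j\to\cH_i\otimes W$ we mean a $U_q$-linear map on finite vectors, whose values may be formal series in the degree. The next lemma is standard \cite{DJO}.

\begin{Lemma}\label{uniq}
An intertwiner is determined by the coefficient $v\in W$ of $u_i$ in the image of $u_j$, and $e_lv=0$ for $l\ne i$. It is unique up to a scalar when $(j,W)$ is $(i-1,\bar V)$, $(i+2,V(z)\otimes V(z'))$ or $(i,\bar V(z)\otimes V)$.
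\end{Lemma}

\begin{proof}
The image of $u_j$ is killed by all $e_l$. Its component of lowest degree is therefore killed by all $e_l\otimes1$, and must have degree zero. The vectors of degree one are multiples of $f_iu_i$, which gives $e_lv=0$ for $l\ne i$. In the three cases $v$ lies in a weight space of dimension $1$, $2$ and $n$, and these conditions leave one dimension.
\end{proof}

\begin{Proposition}\label{VO}
There are bounded operators $\Phi_\al:\cH_{i+1}\to\cH_i$ such that $\Phi=\sum_\al\Phi_\al\otimes|\al\rangle$ is an intertwiner to $\cH_i\otimes V$, and
\begin{equation}\label{iso}
\sum_\al\Phi_\al^\dagger\Phi_\al=1,\qquad\sum_\al\Phi_\al\varrho_{i+1}\Phi_\al^\dagger=\varrho_i,\qquad G\Phi_\al G^{-1}=\Phi_{\al+1}.
\end{equation}
The operators $\Phi_\al(z)=\zeta^D\Phi_\al\zeta^{-D}$ form an intertwiner for $V(z)$, and $\|\Phi_\al(z)\|\le1$ on $\overline S$. The operator $\Phi_\al$ preserves $\cD$ and sends finite vectors to $\cD'$. Its adjoint sends finite vectors to $\cD$.
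\end{Proposition}

\begin{proof}
Let $|1^l\rangle$ be the column of $l$ boxes, and put
\[
\xi=\sum_{l\ge0}c_l\,|1^l\rangle\otimes|i+1-l\rangle,\qquad c_l=(-q)^lq^{\lfloor l/n\rfloor}.
\]
This vector has the weight of $u_{i+1}$. Let $j=i-l$, and let $\epsilon=1$ if $l\equiv-1 \pmod n$ and $\epsilon=0$ otherwise. By (\ref{Fock}), the coefficient of $|1^l\rangle\otimes|j\rangle$ in $e_j\xi$ is
\[
c_{l+1}q^{-(1+\epsilon)/2}+c_lq^{(1+\epsilon)/2}=0 .
\]
There are no other terms, so all $e_j$ kill $\xi$.

Project $\xi$ orthogonally on $\cH_i\otimes V$, which commutes with $U_q$ and $D$, and normalize it. We obtain a unit highest weight vector $\xi_i\in\cD'\otimes V$. For $x,y\in U_q$, both $\langle x\xi_i,y\xi_i\rangle$ and $\langle xu_{i+1},yu_{i+1}\rangle$ are fixed by the commutation relations, so they are equal. Hence $\Phi:xu_{i+1}\mapsto x\xi_i$ is an isometry. It is $G$-covariant by construction.

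The reflection $j\mapsto-j$ of the Dynkin diagram exchanges $V$ and $\bar V$, with $\al\mapsto1-\al$. It is implemented by a unitary $J:\cH_i\to\cH_{-i}$ that preserves $D$. So the operators $\bar\Phi_\al=J\Phi_{1-\al}J^{-1}$ form an isometric intertwiner $\cH_i\to\cH_{i+1}\otimes\bar V$.

On the other hand, taking adjoints in the intertwining relations shows that the $\Phi_\al^\dagger$ form an intertwiner for $\bar V$ with $\zeta=-q^{-1}$. By Lemma \ref{uniq} and comparison in degree zero,
\begin{equation}\label{dual}
(-q)^D\Phi_\al^\dagger(-q)^{-D}=\bar\Phi_\al .
\end{equation}
The second relation in (\ref{iso}) is the statement that $\bar\Phi$ is an isometry. Equation (\ref{dual}) also gives $\|\Phi_\al(z)\|\le1$ for $\re z=w$. The same bound holds for $\re z=0$, and so on $\overline S$ by the maximum principle. The statements on domains follow from $\zeta^D\Phi_\al=\Phi_\al(z)\zeta^D$, from $\xi_i\in\cD'\otimes V$ and from (\ref{dual}).
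\end{proof}

For two families of operators we write $XY=\sum_{\al,\be}X_\al Y_\be\otimes|\al,\be\rangle$. Let $L^{\al'\be'}_{\al\be}=\langle\al',\be'|L|\al,\be\rangle$. The exchange relations of \cite{DO,Koy} hold as identities between bounded operators:
\begin{align}
PL(z)\,\Phi(z)\Phi&=\kappa(z)\,\Phi\,\Phi(z)&&(z\in\overline S),\label{ex1}\\
\sum_{\al',\be}L^{\al'\be'}_{\al\be}(z)\,\Phi_\be\Phi_{\al'}(z)^\dagger&=\kappa(z)\,\Phi_\al(z)^\dagger\Phi_{\be'}&&(\re z=w).\label{ex2}
\end{align}
They are proved in Appendix C. Differentiating (\ref{ex1}) at $z=0$ along the imaginary axis gives, on $\cD$,
\begin{equation}\label{tele}
(h-e_g)\,\Phi\Phi=\sinh\eta\,(\Phi'\Phi-\Phi\Phi'),\qquad\Phi'_\al=\tfrac2n[D,\Phi_\al].
\end{equation}

We also need to know that a long product of vertex operators forgets the state on which it acts. Put $\cE(\sigma)=\sum_\al\Phi_\al\sigma\Phi_\al^\dagger$. The following is proved in Appendix D.

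\begin{Proposition}\label{mix}
For every trace class operator $\sigma$ on $\cH$,
\[
\Big\|\cE^N(\sigma)-\sum_i\tr(1_i\sigma)\,\varrho_{i-N}\Big\|_1\longrightarrow0\qquad(N\to\infty).
\]
\end{Proposition}

\section{Ground states and correlation functions}

For $i\in\Z_n$ define
\begin{equation}\label{trace}
\big\langle E_1^{\be_1\al_1}\cdots E_m^{\be_m\al_m}\big\rangle_i
=\frac{\tr_{\cH_{i+m}}\big(q^{2D}\,\Phi_{\be_m}^\dagger\cdots\Phi_{\be_1}^\dagger\,\Phi_{\al_1}\cdots\Phi_{\al_m}\big)}{\tr_{\cH_{i+m}}q^{2D}} .
\end{equation}
These are the traces postulated in \cite{JMMN,Koy}, written in the principal gradation. By (\ref{iso}) they are consistent under removal of a site at either end. They therefore define $n$ states of the infinite chain, which the shift permutes cyclically.

\begin{Theorem}\label{th2}
Let $N\to\infty$ with $N+k\equiv0\pmod n$, and let $\mathcal G_N$ be the span of the $n$ lowest eigenvectors of $H_N$. There are orthonormal bases $\{\Omega_i\}$ of $\mathcal G_N$ such that, for every $m$ and every operator $A$ on the sites $1,\dots,m$,
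\begin{equation}\label{conv}
\langle\Omega_j|A|\Omega_i\rangle\longrightarrow\delta_{ij}\langle A\rangle_i .
\end{equation}
For normalized eigenvectors of the transfer matrix in $\mathcal G_N$, the expectation of $A$ tends to $\frac1n\sum_i\langle A\rangle_i$.
\end{Theorem}

\begin{proof}
Let $\Pi_i$ be the projection on the vectors of $\cH_i$ of degree at most $M$, and set
\begin{equation}\label{mps}
\psi_i=\sum_{\al_1,\dots,\al_N}\tr\big(G^N\Pi_i\,\Phi_{\al_1}\cdots\Phi_{\al_N}\big)\,|\al_1,\dots,\al_N\rangle .
\end{equation}
We take $N\to\infty$ first and then $M\to\infty$.

Put $\al_0=\al_N+k$. Then $\Phi_{\al_N}G^N=G^N\Phi_{\al_0}$, and the boundary term of $H_N$ acts as $h$ on the pair $(\al_0,\al_1)$. For a family of finite rank operators $Z_{\al_0\dots\al_m}$ mapping each $\cH_{j+m+1}$ to $\cH_j$, let $\psi[Z]$ be the vector with components
\[
\tr\big(G^NZ_{\al_0\dots\al_m}\Phi_{\al_{m+1}}\cdots\Phi_{\al_{N-1}}\big).
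\]
Thus $\psi_i=\psi[\Phi\Pi_i\Phi\cdots\Phi]$. We claim that
\begin{equation}\label{gram}
\lim_{N\to\infty}\big\langle\psi[Z'],\psi[Z]\big\rangle=\sum_{\al_0,\dots,\al_m}\tr\big(Z_{\al_0\dots\al_m}\,\varrho\,Z'^{\,\dagger}_{\al_0\dots\al_m}\big).
\end{equation}
Indeed, a pair of rank one operators $|a\rangle\langle b|$ and $|a'\rangle\langle b'|$ contributes
\[
\langle b|\,\cE^{N-m-1}\big(G^N|a\rangle\langle a'|G^{-N}\big)\,|b'\rangle,
\]
which tends to $\langle a'|a\rangle\langle b|\varrho|b'\rangle$ by Proposition \ref{mix}. From (\ref{gram}) and (\ref{iso}) we obtain
\begin{equation}\label{loc}
\lim_M\lim_N\,\langle\psi_j|A|\psi_i\rangle=\delta_{ij}\langle A\rangle_i .
\end{equation}
With $A=1$ this shows that the $\psi_i$ are asymptotically orthonormal.

Next apply (\ref{tele}) to the bonds $(j,j+1)$, $1\le j<N$, in (\ref{mps}). All the operators act on vectors of $\cD$, and the sum telescopes. Adding the boundary bond gives
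\[
(H_N-Ne_g)\psi_i=\psi[Z],\qquad Z=(h-e_g)\,\Phi\Pi_i\Phi+\sinh\eta\,(\Phi\Pi_i\Phi'-\Phi'\Pi_i\Phi).
\]
The operators $\Phi'\Pi_i$ and $\Pi_i\Phi'$ are bounded by Proposition \ref{VO}, so (\ref{gram}) applies. By (\ref{tele}) we may replace $\Pi_i$ by $\Pi_i-1_i$ in $Z\varrho^{1/2}$.

Take $1<\zeta<q^{-1}$. The relation $\zeta^D\Phi=\Phi(z)\zeta^D$ shows that $\Phi'\zeta^{-D}$ is bounded, and that $\zeta^D\Phi\varrho^{1/2}$ and $\Phi'\varrho^{1/2}$ are Hilbert--Schmidt. The operator $\Pi_i-1_i$ commutes with $D$ and tends strongly to zero. So $Z\varrho^{1/2}\to0$ in Hilbert--Schmidt norm, and
\[
\lim_M\lim_N\|(H_N-Ne_g)\psi_i\|=0 .
\]

By the gap in Theorem \ref{th1}, the distance from $\psi_i$ to $\mathcal G_N$ tends to zero. Let $M=M(N)$ grow slowly enough, project the $\psi_i$ on $\mathcal G_N$ and orthonormalize them. Since $\dim\mathcal G_N=n$, we obtain a basis $\Omega_i$ with $\|\Omega_i-\psi_i\|\to0$. Now (\ref{loc}) gives (\ref{conv}).

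Finally, $t(0)\psi_i=\psi[\Phi\Phi\Pi_i]$, so $t(0)\Omega_i-\Omega_{i-1}\to0$ by (\ref{gram}). The coefficients of a normalized eigenvector of $t(0)$ in the basis $\Omega_i$ therefore have moduli tending to $n^{-1/2}$. This proves the last assertion.
\end{proof}

Write $(x;p)_\infty=\prod_{l\ge0}(1-xp^l)$.

\begin{Corollary}\label{cor}
The limiting states $\langle\,\cdot\,\rangle_i$ have the following properties.
\begin{itemize}
\item[(i)] They are gapped ground states of the infinite chain: for every local $A$,
\[
\langle A^\dagger[H,A]\rangle_i\ge\Delta_0\big(\langle A^\dagger A\rangle_i-|\langle A\rangle_i|^2\big).
\]
\item[(ii)] As $m\to\infty$, the decreasing sequence of eigenvalues of the density matrix of $m$ consecutive sites converges in $\ell^1$ to that of $\varrho_0\otimes\varrho_0$. The entanglement levels thus have spacing $2\eta$, with multiplicities generated by the square of (\ref{char}).
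\item[(iii)] Koyama's formula holds: whenever $x^n=1$,
\begin{equation}\label{pol}
\sum_\al x^\al\,\langle E^{\al\al}_j\rangle_i=x^{i+j}\,\frac{(q^2;q^2)_\infty^2}{(q^2x;q^2)_\infty\,(q^2/x;q^2)_\infty}.
\end{equation}
In particular, the $n$ states are distinct and have period $n$ for every $\eta>0$.
\end{itemize}
\end{Corollary}

\begin{proof}
(i) The left side is the limit of $\langle A\Omega_i|H_N-Ne_g|A\Omega_i\rangle$. By (\ref{conv}), the projection of $A\Omega_i$ on $\mathcal G_N$ has norm tending to $|\langle A\rangle_i|$. Now apply Theorem \ref{th1}.

(ii) Let $a$ and $b$ run over homogeneous orthonormal bases of $\cH_{i+m}$ and $\cH_i$. The density matrix is $\sum_{a,b}|v_{ab}\rangle\langle v_{ab}|$, where $v_{ab}$ has the components $\langle b|\Phi_{\al_1}\cdots\Phi_{\al_m}\varrho^{1/2}|a\rangle$. Its nonzero spectrum is that of the Gram matrix of the $v_{ab}$. By Proposition \ref{mix} this matrix tends entrywise to $\varrho_0\otimes\varrho_0$. Both are positive with trace one, so the convergence holds in trace norm.

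(iii) We use a difference equation, in the manner of \cite{JMN}. Let $\Phi_{\al,r}$ be the part of $\Phi_\al$ that raises the degree by $r$. By conservation of weight, it vanishes on $\cH_i$ unless $\al\equiv i-r$. Put
\[
F(\zeta)=\sum_{r\in\Z}\zeta^r\sum_\al\tr\big(\varrho_i\,\Phi_{\al,r}^\dagger\Phi_{\al,r}\big).
\]
This does not depend on $i$, and the left side of (\ref{pol}) is $x^{i+j}F(1/x)$. We have $F(1)=1$, and $F(\zeta)=F(1/\zeta)$ by (\ref{dual}). Also $F(q^2)=\sum_\al\tr(\varrho_{i-1}\Phi_\al\Phi_\al^\dagger)\le n$. So $F$ is holomorphic for $q^2<|\zeta|<q^{-2}$.

In (\ref{ex2}) set $\be'=\al$, sum over $\al$ and take the trace with $\varrho_i$. From (\ref{L}),
\[
\sum_\al L^{\al'\al}_{\al\be}(z)=\delta_{\al'\be}\,\sinh z\,\frac{1-q^2\zeta}{q(\zeta-1)} .
\]
We obtain, for $|\zeta|=q^{-1}$,
\[
\kappa(z)F(q^2\zeta)=\sinh z\,\frac{1-q^2\zeta}{q(\zeta-1)}\,F(\zeta).
\]
Hence $Y(\zeta)=F(\zeta)(q^2\zeta;q^2)_\infty(q^2/\zeta;q^2)_\infty$ satisfies
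\[
Y(q^2\zeta)=\frac{\sinh z}{q\zeta\kappa(z)}\,Y(\zeta).
\]
By (\ref{kappa}) the multiplier has the form $\exp\sum_{l\ne0}m_l\zeta^{nl}$, with a series that converges near $|\zeta|=q^{-1}$. The function $Y_0=\exp\sum_{l\ne0}m_l\zeta^{nl}/(q^{2nl}-1)$ solves the same equation, and it is holomorphic without zeros on $q\le|\zeta|\le q^{-1}$. So $Y/Y_0$ is an elliptic function without poles, and is constant. Thus $Y$ depends only on $\zeta^n$, and $Y(x)=Y(1)$ is (\ref{pol}).
\end{proof}

\section{Conclusions}

For every $n\ge3$ and $\eta>0$ we have derived from the finite trigonometric $su(n)$ chain the existence of a gap, the $n$-fold degeneracy of the ground state, and the trace formula (\ref{trace}) for all local correlation functions. Theorem \ref{th2} covers the periodic chain with $N\equiv0$ and the spin torus with $N\equiv-1$ modulo $n$. For the other lengths, Theorem \ref{th1} shows that every low-lying state carries a kink.

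Some questions are not settled here. We have not shown that every sum of kink energies occurs, so $\Delta_0$ is proved only as a lower bound for the gap. We have also not computed the correlation functions of states with kinks. Finally, the estimates are not uniform as $\eta\to0$.

\appendix

\section*{Appendix A: Fused transfer matrices}
\setcounter{section}{1}\setcounter{equation}{0}

Let $W_{a,s}$, $1\le a\le n-1$, be the irreducible $U_q(gl_n)$-module whose diagram is a rectangle of height $a$ and width $s$. Let $\mathsf m_\al$ be its weight operators. We use three known facts.
\begin{itemize}
\item[(a)] $W_{a,s}$ is an evaluation module of $U_q$ \cite{Jim}. For a suitable origin of $z$ there is an entire intertwiner $PL_{a,s}(z):W_{a,s}(z)\otimes V\to V\otimes W_{a,s}(z)$, whose diagonal blocks with respect to $V$ are
\begin{equation}\label{diag}
L_{a,s}(z)_{\al\al}=\sinh\big(\eta\,\mathsf m_\al+\tfrac{a-s}2\eta-z\big).
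\end{equation}
The tensor product is reducible exactly when $z\equiv\pm p\eta$ modulo $i\pi$, and $L_{1,1}=L$.
\item[(b)] Every $U_q$-module whose restriction to $U_q(sl_n)$ is this rectangle is isomorphic to some $W_{a,s}(z)$ \cite{CP}.
\item[(c)] The product $W_{a,1}(\eta/2)\otimes W_{a,1}(-\eta/2)$ has two simple composition factors, $W_{a,2}$ and $W_{a-1,1}\otimes W_{a+1,1}$ \cite{KNS,Nak}. Here $W_{0,1}$ and $W_{n,1}$ are trivial.
\end{itemize}

In (b), the value of $z$ modulo $i\pi$ can be read off from the reducibility points in (a). Apply this to the Hermitian dual of $W=W_{a,s}$. Those points are symmetric under $z\mapsto-\bar z$, so $W$ has an invariant Hermitian form. The form is definite because $W$ is irreducible under $U_q(sl_n)$. Thus $W$ is unitary.

Apply (b) next to the twist of $W$ by the rotation $j\mapsto j+1$. We get a unitary $g_W$ of order $n$ that implements the rotation. By (\ref{diag}), $L_{a,s}$ commutes with $g_W\otimes g$.

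Schur's lemma and evaluation on the product of highest vectors give the first of the relations
\begin{equation}\label{unit}
L_{a,s}(-\bar z)^\dagger L_{a,s}(z)=\sinh(p\eta-z)\sinh(p\eta+z),\qquad
L_{a,s}(z)^{t}=-L_{n-a,s}(w-\bar z)^\dagger .
\end{equation}
In the second, $t$ is transposition in $W$, and the dual space is identified unitarily with $W_{n-a,s}$. To see it, note that the antipode multiplies $e_j$ and $f_j$ by $-q^{\mp1}$. The dual of a unitary module is therefore a unitary module with $\re z$ shifted by $w$. The partial transpose is an intertwiner for this dual module. Fact (b) identifies the module, and (\ref{diag}) fixes the imaginary shift and the scalar.

The function (\ref{kappa}) has modulus $|\sinh(p\eta+z)|$ on $\re z=0$, and $\kappa_{a,s}(z)=\kappa_{n-a,s}(w-z)$. For $s\ge1$ and $1\le a\le n-1$ it is holomorphic without zeros on $-\eta<\re z<w+\eta$. By (\ref{unit}), the monodromy matrix $T_{a,s}$ built from $L_{a,s}/\kappa_{a,s}$ is unitary on the left edge of $S$, and its partial transpose is unitary on the right edge. Its entries have norm at most $1$ on both edges, and hence on $\overline S$.

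Let $t_a$ and $\tilde t_a$ be the traces of $g_W^kT_{a,s}$ for $s=1$ and $s=2$. They commute by the Yang--Baxter equation, since the fused $R$-matrices inherit the rotation invariance of $L$. This proves (F1) and (F2).

By (c), the product $L_{a,1}(z+\eta/2)L_{a,1}(z-\eta/2)$ on two auxiliary spaces is block triangular. Comparison of the diagonal entries (\ref{diag}) shows that its two diagonal blocks are
\[
L_{a-1,1}(z)L_{a+1,1}(z)\qquad\text{and}\qquad\sinh(\tfrac a2\eta-z)\,L_{a,2}(z).
\]
Here $L_{0,1}=-\sinh(\frac\eta2+z)=-\kappa_{0,1}$ and $L_{n,1}=\sinh(\frac{n+1}2\eta-z)=\kappa_{n,1}$. By Schur's lemma, the twist acts on each block as the twist of that block times a root of unity. Formula (\ref{kappa}) gives
\[
\kappa_{a,1}(z+\tfrac\eta2)\kappa_{a,1}(z-\tfrac\eta2)=\kappa_{a-1,1}(z)\kappa_{a+1,1}(z)=\kappa_{a,0}(z)\kappa_{a,2}(z).
\]
Absorbing a phase in $\tilde t_a$, we obtain (\ref{Tsys}) with $\chi_a(z)=\sinh(\frac a2\eta-z)/\kappa_{a,0}(z)$. This function has periodic modulus, equal to $1$ on $\partial S$, and it vanishes at $z=a\eta/2$. Hence $|\chi_a|<1$ on $S$, which is (F3).

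\section*{Appendix B: The limit of large anisotropy}
\setcounter{section}{2}\setcounter{equation}{0}

Consider a sequence as in the proof of Theorem \ref{th1}, with $\eta\to\infty$. Locally uniformly in $z\in\mathbb C$,
\[
L(z)/\kappa(z)\to P\,d(z),\qquad d(z)|\al,\be\rangle=\zeta^{-[\be-\al-1]}|\al,\be\rangle .
\]
Since $T(-\bar z)^\dagger=T(z)^{-1}$, the operator $t(-\bar z)^\dagger t(z)$ is the trace over $X\in\operatorname{End}V$ of the operator-valued map
\[
X\mapsto T(z)^{-1}(g^{-k}Xg^k)_0\,T(z).
\]
This map fixes $X=1$. So $t(-\bar z)^\dagger t(z)-1$ is its trace on $\operatorname{End}V/\mathbb C1$.

Apart from the twist, the map is a product of one-site maps. The limiting one-site map is $X_0\mapsto d^{-1}X_jd$. It sends every $X$ to a matrix that is diagonal in the auxiliary space, and every diagonal $X$ to one that is scalar there. On the quotient, the product of two consecutive one-site maps therefore has norm $o(1)$. It follows that
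\begin{equation}\label{inv}
\La(z)\,\overline{\La(-\bar z)}\to1
\end{equation}
locally uniformly on $\mathbb C$.

In particular, $\log|\La|$ is eventually harmonic on any fixed vertical strip. It is $i\pi$-periodic, at most $\log n$ on the right half of the strip, and bounded below at $x_0$ by (\ref{x0}). By Harnack's inequality it is bounded on each line $\re z=x>0$. By (\ref{inv}) it is bounded on $\re z=-x$, and hence between the two lines.

A subsequence therefore converges to an entire function $\La$ without zeros, with $|\La|=1$ on the imaginary axis and $|\La|\le n$ to its right. By the Phragm\'en--Lindel\"of principle $|\La|\le1$ there. A nonnegative harmonic function on a half-plane that vanishes on the boundary is linear, so $\La(z)\doteq e^{-\gamma z}$ with $\gamma\ge0$. Finally (\ref{Ht}) gives $E/\sinh\eta\to\gamma$ and $\gamma\in\frac2n\Z$.

\section*{Appendix C: Proof of the exchange relations}
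\setcounter{section}{3}\setcounter{equation}{0}

Let $z\in\overline S$. In each of the products $\Phi(z)\Phi$ and $\Phi\Phi(z)$, the right factor sends finite vectors to $\cD$ and the left factor is bounded. So both products are intertwiners. Both are injective, because $\zeta^{-D}\Phi(z)=\Phi\zeta^{-D}$. By Lemma \ref{uniq},
\begin{equation}\label{r}
PL(z)\,\Phi(z)\Phi=r(z)\,\Phi\Phi(z).
\end{equation}
The scalar $r$ is the same on all $\cH_i$, by $G$-covariance. It is holomorphic on $S$ and continuous on $\overline S$, with periodic modulus, and $r(0)=\sinh\eta$.

The function $r$ has no zeros. Indeed, by Lemma \ref{uniq} the coefficient of $u_i$ in $\Phi(z)\Phi u_{i+2}$ is a nonzero multiple of
\[
v=|j,j+1\rangle-q\zeta^{-1}|j+1,j\rangle,\qquad j=i+1,
\]
and $\langle j,j+1|PL(z)v\rangle=\zeta^{-1}\sinh(\eta+z)\ne0$.

For $\re z=0$ both products are isometries and $L/\kappa$ is unitary, so $|r|=|\kappa|$.

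Let $\re z=w$. By (\ref{dual}), the operators $\Phi_\al(z)^\dagger$ form an isometric intertwiner for a unitary module $\bar V(y)$. The standard pairing $V(z)\otimes\bar V(y)\to\mathbb C$ is invariant, and so is the vector $\sum_\al|\al,\al\rangle\in\bar V(y)\otimes V(z)$. The partial transpose of $L(z)$ therefore intertwines $V\otimes\bar V(y)$ with $\bar V(y)\otimes V$.

Lemma \ref{uniq} now gives (\ref{ex2}) with some scalar $\tilde r$ in place of $\kappa$. Since the partial transpose of $L/\kappa$ is unitary, $|\tilde r|=|\kappa|$. Multiply this relation on the left by $\Phi_\al(z)$ and sum over $\al$. Using (\ref{r}) and $\sum_\al\Phi_\al(z)\Phi_\al(z)^\dagger=1$, we get $r\,\Phi_{\be'}=\tilde r\,\Phi_{\be'}$. So $r=\tilde r$.

Thus $r/\kappa$ has no zeros, and its modulus is periodic and equal to $1$ on $\partial S$. It is therefore the constant $1$. This proves (\ref{ex1}) and (\ref{ex2}).

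\section*{Appendix D: Proof of Proposition \ref{mix}}
\setcounter{section}{4}\setcounter{equation}{0}

We first prove two properties of the modes $\Phi_{\al,r}$, which raise the degree by $r$.
\begin{itemize}
\item[(P1)] Every nonzero homogeneous vector is mapped to a nonzero vector of degree zero by some product of modes.
\item[(P2)] Products of modes applied to the $u_i$ span all finite vectors.
\end{itemize}
Suppose that $v\ne0$ in $\cH_{i+1}$ has positive degree and is killed by all modes with $r<0$. By the intertwining relation the same holds for $e_jv$. Applying generators $e_j$ repeatedly, we reach a nonzero multiple of $f_{i+1}u_{i+1}$. But $\Phi f_{i+1}u_{i+1}=f_{i+1}\xi_i$ has a nonzero component along $u_i\otimes|i+2\rangle$. This contradiction proves (P1).

By symmetry (P1) holds for $\bar\Phi$, and hence for the adjoint modes by (\ref{dual}). The orthogonal complement of the span in (P2) is graded, invariant under the adjoint modes, and zero in degree zero. So it vanishes, which proves (P2).

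On the Hilbert space of Hilbert--Schmidt operators on $\cH$ define
\[
\cT(z)X=\sum_\al\Phi_\al(z)\,X\,\Phi_\al(w-\bar z)^\dagger\qquad(z\in\overline S).
\]
For imaginary $y$, the maps
\[
I_1X=(\Phi_\al(y)X)_\al,\qquad I_2X=(X\Phi_\al(w+y))_\al
\]
are isometries by (\ref{iso}), and $\cT(y)=I_2^\dagger I_1$. Also $(\cT(z)X)^\dagger=\cT(w-\bar z)X^\dagger$. So $\cT$ is a contraction on both edges, and hence on $\overline S$.

We use the following theorem \cite{SF}: a contraction of a Hilbert space is the orthogonal sum of a unitary operator and an operator whose powers tend weakly to zero. Let $\mathcal U$ be the space of the unitary part of $\cT(w/2)$. It contains the operators $q^D1_i$, which $\cT(z)$ permutes cyclically. We claim that they span it.

Let $X\in\mathcal U$ and $X_j=\cT(w/2)^jX$ for $j\in\Z$. The holomorphic function $\langle X_{j+1},\cT(z)X_j\rangle$ attains its maximal modulus at $z=w/2$, so it is constant. On the imaginary axis this forces $I_1X_j=I_2X_{j+1}$. Expanding in modes, we get
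\begin{equation}\label{modes}
\Phi_{\al,r}X_j=q^{-r}X_{j+1}\Phi_{\al,r}.
\end{equation}
These equations hold separately for the parts of the $X_j$ that raise the degree by a fixed $d$. We treat each such part in turn.
\begin{itemize}
\item If $d>0$, then $\langle u_i|X_j=0$ for all $i,j$. By (\ref{modes}) and (P1), $X_j=0$.
\item If $d<0$, then $X_ju_i=0$ for all $i,j$. By (\ref{modes}) and (P2), $X_j=0$.
\item Let $d=0$. In degree zero, $\Phi_{\al,0}$ is a nonzero multiple of $|u_{\al-1}\rangle\langle u_\al|$. So (\ref{modes}) gives $\langle u_\al|X_j=x_{j,\al}\langle u_\al|$ with $x_{j+1,\al-1}=x_{j,\al}$. The operators $X_j-\sum_\al x_{j,\al}q^D1_\al$ satisfy (\ref{modes}) and are killed by every $\langle u_i|$. They vanish as in the first case.
\end{itemize}
This proves the claim.

Now $\cT(z)X=\zeta^D\,\cT(0)(\zeta^{-D}X\zeta^D)\,\zeta^{-D}$ for homogeneous $X$. The matrix elements of $\cT(0)^N$ and $\cT(w/2)^N$ between homogeneous operators therefore differ by a factor independent of $N$. The factor is $1$ when the two degrees agree. Moreover $\cE^N(Xq^D)=(\cT(0)^NX)\,q^D$.

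Hence, for $\sigma=|v\rangle\langle v|$ with $v$ finite, every matrix element of
\[
\cE^N(\sigma)-\sum_i\tr(1_i\sigma)\,\varrho_{i-N}
\]
tends to zero. Both terms are positive operators of trace $\|v\|^2$, and the second is periodic in $N$. So the convergence holds in trace norm. Such $\sigma$ span a dense subspace of the trace class, on which $\cE$ is a contraction. This proves the proposition.

\end{document}
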